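\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}

\title{On Two-Type Annihilating Random Walks\\ with Uniform Births}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper is about the reaction $A+B\to\emptyset$ on $\Z^d$, when particles of both types are born everywhere at the same rate and perform random walks at two positive rates, which need not be equal. It was predicted in the 1980s that such a system has a steady state only above dimension two. We prove this prediction. In dimensions one and two, the density grows like $t^{1/4}$ and $\sqrt{\log t}$. In higher dimensions, we construct by coupling from the past one stationary regime for each value of the mean charge, and we show that it attracts all ergodic initial conditions with this charge. We then derive an exact balance equation for its two-point function. Finally, we show that its scaling limit is the Gaussian free field.
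\end{abstract}

\section{Introduction}

This paper studies a system of particles of two types, $A$ and $B$, which are born uniformly in space and time, walk independently, and annihilate in pairs of opposite types.

The question is whether annihilation can keep up with the births. The classical rate equation says that it always does. But annihilation conserves the difference between the numbers of $A$'s and $B$'s, so the fluctuations of this difference can only be removed by diffusion. Anacker and Kopelman \cite{AK} observed in simulations that the two types may then separate into domains. The analyses of \cite{Zh,BD,LWK} led to the prediction that a steady state exists only for $d>2$, with long-range correlations, and that the density diverges for $d\le2$.

The main results hold for all birth rates and all positive jump rates. They are
(i) the growth laws $t^{1/4}$ for $d=1$ and $\sqrt{\log t}$ for $d=2$ (Theorem \ref{thm:low});
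(ii) the existence, classification and attractivity of the translation invariant stationary regimes for $d\ge3$ (Theorem \ref{thm:stat});
(iii) an exact formula for a two-point function of these regimes (Theorem \ref{thm:bal});
(iv) their convergence to the Gaussian free field (Theorem \ref{thm:gff}).

When the two jump rates are equal, the second moments of the charge solve a closed linear equation. This underlies the physical predictions, and the recent preprint \cite{QL} also treats identical walks. The equation gives an upper bound on the density, but it does not determine the density or the stationary laws. When the rates differ, it is no longer closed. We know of no earlier proof of (i), (ii) or (iv), even for equal rates. The rigorous work that we know concerns the system without births: see Bramson and Lebowitz \cite{BL} for equal rates, \cite{CRS,JJLS} for unequal rates, and \cite{BP} for an immobile type. We do not treat an immobile type, nor stationary laws that are not translation invariant.

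Our starting point is the method of Baccelli, Mathieu and Norros \cite{BMN} for motionless points of one type that kill each other. They run two copies of the process on the same randomness and follow the points that are alive in one copy only. The mean number of these points cannot grow, a local event makes it decrease, and coupling from the past gives the stationary regime. Here a single discrepancy never dies, because charge is conserved, and discrepancies of one sign could gather in large regions. We rule this out with an energy estimate. We also use the surviving discrepancy as a probe: it is a time-changed simple random walk, and this is how recurrence and transience enter.

Several other ideas are borrowed. The single discrepancy is the tracer of \cite{CRS}, and the coupling of attractive systems goes back to \cite{Li,An}. Energy estimates in a negative Sobolev norm are classical for nonlinear diffusions. The proof of (iv) follows the plan of \cite{NS,GOS}, in which a variance is represented by a walk that is then homogenized. Its invariant density is built in the spirit of \cite{La,Ko}.

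Sections \ref{sec:model} and \ref{sec:finite} define and construct the process. Section \ref{sec:coupling} studies the discrepancies, and Section \ref{sec:diff} gives the differential equations for second moments. The growth laws are proved in Section \ref{sec:growth} and the stationary regimes are built in Section \ref{sec:stat}. Section \ref{sec:bal} describes their large-scale structure. The appendix contains the homogenization of the tracer and a table of notation.

\section{Model}\label{sec:model}

\subsection{Model Description}

Fix $d\ge1$ and $\lambda,D_A,D_B>0$. Put $D_-=D_A\wedge D_B$ and $D_+=D_A\vee D_B$. Constants $c,C>0$ depend only on these parameters, unless we say otherwise.

\subsubsection{Particle Viewpoint}
Particles of each type are born at each site at rate $\lambda$. They perform simple random walks with total jump rate $D_A$ or $D_B$, according to their type. A particle that is born at, or jumps to, a site holding particles of the other type annihilates at once with one of them. The state is the \emph{charge} $\zeta_t(x)\in\Z$, which is the number of $A$'s minus the number of $B$'s at $x$. Let
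\[
\varphi(n)=D_An^+-D_Bn^-,\qquad a(n)=\varphi(n+1)-\varphi(n)\in[D_-,D_+].
\]
Particles leave the site $x$ at total rate $|\varphi(\zeta(x))|$.

\subsubsection{Clock Viewpoint}
We drive the process with independent Poisson clocks on the time axis $\R$.
\begin{itemize}
\item The birth clock $(x,\pm)$ has rate $\lambda$. A ring replaces $\zeta$ by $\zeta\pm\delta_x$.
\item For neighbours $y\sim x$ and $k\in\Z\setminus\{0\}$, the jump clock $(x,y,k)$ has rate $D_A/2d$ if $k>0$ and $D_B/2d$ if $k<0$. A ring is \emph{effective} if $0<k\le\zeta(x)$ or $\zeta(x)\le k<0$. It then replaces $\zeta$ by $\zeta+\operatorname{sgn}(k)(\delta_y-\delta_x)$.
\end{itemize}
An initial condition is always independent of the later rings.

\subsection{Problem Statement}
Call a random configuration \emph{homogeneous} if its law is translation invariant and $\E|\zeta(0)|<\infty$. Call it \emph{square integrable} if also $\E\zeta(0)^2<\infty$. Starting from a homogeneous configuration, we ask: (i) does the density $\E|\zeta_t(0)|$ stay bounded, and if not, how fast does it grow? (ii) which stationary regimes exist, and which one is reached? (iii) what do they look like at large distances?

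\subsection{Notation and Tools}
Let $(\tau_x\eta)(z)=\eta(z+x)$, $\eta(\psi)=\sum_x\psi(x)\eta(x)$, and $\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$. For $\mu>0$, let $G_\mu=(\mu-\Delta)^{-1}\delta_0$. Then $\mu G_\mu$ is an even probability on $\Z^d$. Its Fourier transform is $\mu/(\mu+\omega(k))$, where $\omega(k)=1-\frac1d\sum_i\cos k_i$. The local limit theorem gives, for $T\ge1$,
\begin{equation}\label{eq:g}
G_{1/T}(0)\le C(1+g(T)^2),\qquad\text{where } g(T)^2=\int_1^Ts^{-d/2}\,ds .
\end{equation}
For $d\ge3$ the Green function $G=G_0$ is finite, $\Delta G=-\delta_0$, and $G(x)\sim a_d|x|^{2-d}$ with $a_d=\frac d2\Gamma(\frac d2-1)\pi^{-d/2}$ \cite[Theorem 1.5.4]{La2}.

Let $N$ be a Poisson process on $I\times X$ with intensity $dz=ds\,\nu(dq)$, where $I$ is a time interval and $\nu$ is $\sigma$-finite. Mecke's formula states that $\E\sum_{z\in N}f(z,N)=\int\E f(z,N+\delta_z)\,dz$ for $f\ge0$. We also use the variance identity of Last and Penrose \cite{LP}: if $F(N)$ is square integrable, then
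\begin{equation}\label{eq:LP}
\Var F=\int\E\Big(\E\big[F(N+\delta_{(s,q)})-F(N)\,\big|\,N\text{ before time }s\big]\Big)^2\,ds\,\nu(dq).
\end{equation}

\section{Construction on Finite Time Horizon}\label{sec:finite}

Let two copies $\zeta,\zeta'$ use the same clocks, and put
\[
w=\zeta'-\zeta,\qquad v=\varphi(\zeta')-\varphi(\zeta).
\]
Then $v(x)$ has the sign of $w(x)$, and $D_-|w|\le|v|\le D_+|w|$. We view $w(x)$ as $|w(x)|$ \emph{discrepancies} of that sign. Only a ring that is effective in exactly one copy can change $w$. Counting these rings gives the following rule.

\medskip
\noindent\textbf{Rule (R).} For each $y\sim x$, one discrepancy jumps from $x$ to $y$ at rate $|v(x)|/2d$. Discrepancies of opposite signs cancel when they meet. Nothing else changes $w$.
\medskip

The state space is $\{\eta:\|\eta\|<\infty\}$, where $\|\eta\|=\sum_xe^{-|x|_1}|\eta(x)|$. It carries every homogeneous law. A \emph{solution} is an adapted process, with $\E\|\zeta_t\|$ locally bounded, whose coordinates are piecewise constant and obey the clocks.

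\begin{lem}\label{lem:constr}
From each initial state at time $s$ there is a unique solution. Two solutions satisfy $\E\|w_t\|\le e^{3D_+(t-s)}\|w_s\|$. Raising the initial state, or adding $A$-births, raises the solution. If the initial condition is homogeneous and square integrable, then $\E\zeta_t(0)^2$ is locally bounded.
\end{lem}
\begin{proof}
By (R), $|w(x)|$ increases only when a discrepancy arrives. This happens at rate at most $\frac{D_+}{2d}\sum_{y\sim x}|w(y)|$. The weights of two neighbours differ by the factor $e<3$. Gronwall's lemma gives the estimate, and hence uniqueness.

Let $\zeta^n$ be the finite system in which the initial particles and the births outside $[-n,n]^d$ are deleted. The discrepancies between $\zeta^n$ and $\zeta^{n+1}$ are created in one shell, and these shells are disjoint. The same estimate shows that the mean number of them that visit a given site during $[s,t]$ is summable in $n$. By the Borel--Cantelli lemma, the path of $\zeta^n(x)$ on $[s,t]$ is eventually independent of $n$. The limit is a solution.

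By (R), the condition $w\ge0$ is preserved in finite systems, and so in the limit. Lastly, a finite system can be realized by giving each particle its own walk. It is then dominated by the system without annihilation, which gives the moment bound.
\end{proof}

Uniqueness gives the flow property, the Markov property and translation covariance. The construction is unchanged if the $A$-births have any bounded deterministic space-time intensity.

\section{Initial Condition and Coupling}\label{sec:coupling}

\subsection{The Density of Discrepancies}
In the language of \cite{BMN}, a positive discrepancy is a zombie of type $A$ (alive in $\zeta'$ only) or an antizombie of type $B$ (alive in $\zeta$ only). When it annihilates a particle present in both copies, the survivor in the other copy takes over its role. The family of a discrepancy therefore never has more than one living member.

Let the pair $(\zeta_0,\zeta_0')$ be jointly homogeneous. Put $\beta_t=\E|w_t(0)|$, and let $r_t$ be the mean rate of cancellations at the origin.

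\begin{lem}\label{lem:beta}
The mean charge $\E\zeta_t(0)$ is constant, and $\beta_t=\beta_0-2\int_0^tr_s\,ds$.
\end{lem}
\begin{proof}
The drift of $\zeta(0)$ is $\Delta[\varphi(\zeta)](0)$, which has mean zero. By translation invariance, discrepancies enter and leave the origin at the same mean rate. A departure lowers $|w(0)|$ by one. An arrival raises it by one, unless it is a cancellation, in which case it lowers it by one.
\end{proof}

\subsection{The Tracer}
Start $\zeta$ from $\eta$ and $\zeta'$ from $\eta+\delta_y$. By (R),
\[
\zeta'_t=\zeta_t+\delta_{Z_t},
\]
where the \emph{tracer} $Z=Z^{y,\eta}$ starts at $y$ and jumps to a uniform neighbour at rate $a(\zeta_t(Z_t))$. We call $\zeta$ its \emph{background}. The tracer is a martingale, and $\E|Z_t-y|^2\le D_+t$.

\begin{lem}\label{lem:green}
Let $d\ge3$ and let $Z,Z'$ be independent copies of $Z^{y,\eta}$. For all $t\ge0$ and $x\in\Z^d$,
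\[
\int_t^\infty\P(Z_s-Z'_s=x)\,ds\le\frac{\E G(Z_t-Z'_t-x)}{2D_-}.
\]
\end{lem}
\begin{proof}
The difference $W=Z-Z'$ jumps to a uniform neighbour at a rate $\alpha_s\ge2D_-$. Hence $G(W_t-x)+\int_0^t\alpha_s1_{\{W_s=x\}}ds$ is a martingale, and $G\ge0$.
\end{proof}

\subsection{A Formula for Variances}
Let $d\ge3$ and let $\psi$ have finite support. Define
\[
\Psi(x)=\sum_z\psi(z)\psi(z+x),\quad [\psi]=\sum_x|\Psi(x)|G(x),\quad K_t^{y,\eta}\psi(x)=\E\psi(x+Z_t^{y,\eta}).
\]
Since $\|K_t^{y,\eta}\psi\|_2^2=\E\Psi(Z_t-Z'_t)$, Lemma \ref{lem:green} gives, for every $y$ and $\eta$,
\begin{equation}\label{eq:K}
\int_0^\infty\|K_t^{y,\eta}\psi\|_2^2\,dt\le\frac{[\psi]}{2D_-}.
\end{equation}
For $y\sim0$, let $\eta_y=\eta-\delta_0$ if $\eta(0)>0$ and $\eta_y=\eta-\delta_y$ otherwise. Put
\begin{equation}\label{eq:Gamma}
\Gamma_t(\eta)=\lambda\|K_t^{0,\eta}\psi\|_2^2+\lambda\|K_t^{0,\eta-\delta_0}\psi\|_2^2
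+\frac{|\varphi(\eta(0))|}{2d}\sum_{y\sim0}\|K_t^{y,\eta_y}\psi-K_t^{0,\eta_y}\psi\|_2^2 .
\end{equation}

\begin{lem}\label{lem:var}
We have $\int_0^\infty\Gamma_t(\eta)\,dt\le C(1+|\eta(0)|)[\psi]$. If $\zeta_0$ is homogeneous and square integrable, then
\[
\E\Var\big(\zeta_t(\psi)\mid\zeta_0\big)=\int_0^t\E\Gamma_{t-s}(\zeta_s)\,ds .
\]
\end{lem}
\begin{proof}
The bound follows from (\ref{eq:K}). For the formula, apply (\ref{eq:LP}) conditionally on $\zeta_0$. By the Markov property, the mean effect of a ring added at time $s$ is the difference between the means of $\zeta_t(\psi)$ for two states at time $s$. For the clock $(x,+)$ these states are $\zeta_s+\delta_x$ and $\zeta_s$. For $(x,-)$ they are $\zeta_s-\delta_x$ and $\zeta_s$. For an effective jump from $x$ to $y$ they are $\eta'+\delta_y$ and $\eta'+\delta_x$ in some order, where $\eta'=\zeta_s-\delta_x$ for an $A$ and $\eta'=\zeta_s-\delta_y$ for a $B$. Each difference is thus expressed by tracers. Translating $x$ to the origin and using homogeneity gives the three terms of (\ref{eq:Gamma}).
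\end{proof}

\section{Differential Equations for Transient Moments}\label{sec:diff}

Let $d\ge1$, and let the initial conditions be jointly homogeneous and square integrable. We treat two cases together:
\[
(X,V,\kappa)=(\zeta,\varphi(\zeta),\lambda)\qquad\text{and}\qquad(X,V,\kappa)=(w,v,0).
\]
Omitting the time index, put
\[
\gamma(x)=\E X(0)X(x),\quad h(x)=\tfrac12\E[X(0)V(x)+X(x)V(0)],\quad j=\E|V(0)|.
\]
The \emph{energy} is $\En_\mu=\sum_xG_\mu(x)\gamma(x)$. If $S$ is the spectral measure of $\gamma$, then $\mu\En_\mu=\int\frac{\mu}{\mu+\omega}\,dS$. Therefore
\begin{equation}\label{eq:spec}
\E\big[(\mu G_\mu*X)(0)^2\big]\le\mu\En_\mu\le\gamma(0),\qquad\lim_{\mu\to0}\mu\En_\mu=S(\{0\}).
\end{equation}
Recall that $S(\{0\})=0$ exactly when the averages of $X$ over large cubes tend to zero in $L^2$.

\begin{lem}\label{lem:ode}
In both cases,
\begin{align}
\frac{d\gamma}{dt}&=2\Delta(h-j\delta_0)+2\kappa\delta_0,\label{eq:ode}\\
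\frac{d\En_\mu}{dt}&\le2\sum_x\mu G_\mu(x)h(x)-2h(0)+2j+2\kappa G_\mu(0).\label{eq:en}
\end{align}
\end{lem}
\begin{proof}
The drift of $X(x)$ is $\Delta V(x)$, which contributes $2\Delta h$. Births contribute $2\kappa\delta_0$ to the quadratic covariation. Jumps contribute $2j$ at $x=0$ and $-2j/2d$ at each neighbour, that is, $-2j\Delta\delta_0$. All terms are integrable by Lemma \ref{lem:constr}. For (\ref{eq:en}), sum against $G_\mu$, use $\Delta G_\mu=\mu G_\mu-\delta_0$, and drop the term $-2j\mu G_\mu(0)$.
\end{proof}

\section{Growth of Transient Densities}\label{sec:growth}

In this section $\zeta_0$ is homogeneous and $\rho(t)=\E|\zeta_t(0)|$.

\subsection{Upper Bound}
\begin{prop}\label{prop:up}
For all $d\ge1$ and $T\ge1$, we have $\rho(T)\le\rho(0)+C(1+g(T))$. In particular, $\rho$ is bounded if $d\ge3$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:beta} it is enough to treat the empty initial condition. Take $X=\zeta$ and $\mu=1/T$. As the increments of $\varphi$ are at least $D_-$,
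\[
h(0)-h(x)=\tfrac12\E\big[(X(0)-X(x))(V(0)-V(x))\big]\ge D_-(\gamma(0)-\gamma(x)).
\]
So (\ref{eq:en}) becomes
\[
\frac{d\En_\mu}{dt}\le-2D_-(\gamma(0)-\mu\En_\mu)+2j+2\lambda G_\mu(0).
\]
Let $J=\int_0^T(j+\lambda G_\mu(0))\,dt$. The first term on the right is nonpositive, so $0\le\En_\mu\le2J$ on $[0,T]$. Integrating the inequality now gives $\int_0^T\gamma(0)\,dt\le(2+1/D_-)J$. Since $j\le D_+\sqrt{\gamma(0)}$, the time average $M$ of $\gamma(0)$ on $[0,T]$ satisfies $M\le C(\sqrt M+G_{1/T}(0))$. By (\ref{eq:g}), $M\le C(1+g(T)^2)$.

To pass to a fixed time, compare $\zeta$ with the copy started empty at time $s$. Lemma \ref{lem:beta} gives $\rho(T)\le\rho(T-s)+\rho(s)$. Averaging over $s\in[0,T]$ gives $\rho(T)\le2\sqrt M$.
\end{proof}

\subsection{Lower Bound}
\begin{prop}\label{prop:low}
If $g(T)\ge1$, then $\rho(T)\ge c\,g(T)$.
\end{prop}
\begin{proof}
Write $g=g(T)$. For $0<t\le T-1$ put
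\[
\bar k(t)=g^{-1}(T-t)^{-d/2},\qquad k(t,x)=\bar k(t)\,1_{\{|x|^2\le2D_+(T-t)\}},
\]
and let both vanish at other times. Then $k\le\bar k\le1$, $\int\bar k\,dt=g$, and $\int\sum_xk^2\,dt\le C$. Let $Y$ be the sum of $k$ over the $A$-births, minus its mean.

We first bound $\E[|\zeta_T(0)|Y^2]$. We have $e^{\pm Y}\le C\,L_\pm$, where $L_\pm$ is the density of the law under which the $A$-births have intensity $\lambda e^{\pm k}$. Indeed, the ratio is $\exp(\lambda\int\sum_x(e^{\pm k}-1\mp k)\,dt)$, and $e^{\pm k}-1\mp k\le k^2$.

Under $L_+$, births are added with intensity at most $2\lambda\bar k(t)$. By Lemma \ref{lem:constr}, the resulting process lies between $\zeta$ and the process with extra $A$-births at rate $2\lambda\bar k(t)$ at \emph{every} site. The latter is homogeneous, so its mean charge at time $T$ exceeds that of $\zeta$ by $2\lambda g$. Hence $\E[|\zeta_T(0)|L_+]\le\rho(T)+2\lambda g$. The same bound holds for $L_-$, by comparison with the process in which each $A$-birth is deleted with probability $\bar k(t)$. As $Y^2\le e^Y+e^{-Y}$, we get
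\[
\E[|\zeta_T(0)|Y^2]\le C(\rho(T)+g).
\]

Next, an $A$-birth added at $(t,x)$ raises $\zeta_T(0)$ by one if its tracer is at the origin at time $T$, and otherwise has no effect on it. By homogeneity, this has the same probability as the event that the tracer created at $(t,0)$ is at $-x$ at time $T$. Mecke's formula and Markov's inequality give
\[
\E[\zeta_T(0)Y]=\lambda\int\bar k(t)\,\P\big(|Z_{T-t}^{0,\zeta_t}|^2\le2D_+(T-t)\big)\,dt\ge\frac{\lambda g}2 .
\]
By the Cauchy--Schwarz inequality, $(\lambda g/2)^2\le C\rho(T)(\rho(T)+g)$. This proves the claim.
\end{proof}

The difference of the densities of $A$'s and $B$'s is constant, so the two propositions give the following result.

\begin{thm}\label{thm:low}
Let $d\in\{1,2\}$. For every homogeneous initial condition and all large $t$, both $\E\zeta_t(0)^+$ and $\E\zeta_t(0)^-$ lie between
\[
c\,t^{1/4}\ \text{ and }\ C\,t^{1/4}\quad(d=1),\qquad c\sqrt{\log t}\ \text{ and }\ C\sqrt{\log t}\quad(d=2).
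\]
In particular, there is no homogeneous stationary regime.
\end{thm}

\section{Construction of the Stationary Regime}\label{sec:stat}

\subsection{Decay of the Density of Discrepancies}

\begin{prop}\label{prop:forget}
Let $(\zeta_0,\zeta_0')$ be jointly homogeneous and square integrable. If the averages of $w_0$ over large cubes tend to zero in $L^2$, then $\beta_t\to0$.
\end{prop}
\begin{proof}
Let $n_t=\E|w_t(0)|(|w_t(0)|-1)$. Say that a nonnegative function of time is \emph{negligible} if its average on $[0,T]$ tends to zero as $T\to\infty$. By Lemma \ref{lem:beta}, $r_t$ is negligible.

\emph{Step 1: $n_t$ is negligible.} Take $X=w$. Then
\[
h(0)-j=\E|v(0)|(|w(0)|-1)\ge D_-n_t,\qquad\E v(0)^2\le D_+^2(n_t+\beta_0).
\]
The sum in (\ref{eq:en}) equals $\E[v(0)(\mu G_\mu*w)(0)]$. By (\ref{eq:spec}), for $0<\epsilon\le1$,
\[
\frac{d\En_\mu}{dt}\le-2D_-n_t+2D_+\sqrt{(n_t+\beta_0)\mu\En_\mu}
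\le-D_-n_t+\frac{C\mu}{\epsilon}\En_\mu+C\epsilon\beta_0 .
\]
Choose $\mu=\epsilon/T$. Gronwall's lemma gives $\En_\mu\le C(\En_\mu(0)+\epsilon\beta_0T)$ on $[0,T]$, where $\En_\mu(0)$ is the initial energy. Integrating the inequality, we get
\[
\frac1T\int_0^Tn_t\,dt\le C\Big(\frac{\mu\En_\mu(0)}{\epsilon}+\epsilon\beta_0\Big).
\]
Let $T\to\infty$, use (\ref{eq:spec}), and then let $\epsilon\to0$.

\emph{Step 2: $p_t(x)=\P(w_t(0)\ne0,\,w_t(x)\ne0)$ is negligible for each $x\ne0$.} Put $b=D_-/2d$, and let $q_t=\P(|w_t(0)|\ge2)\le n_t$. Suppose first that $x\sim0$. By (R),
\[
r_t\ge b\,\P(w(0)w(x)<0),\qquad
\frac{dq_t}{dt}\ge b\big(\P(w(0)w(x)>0)-q_t\big)-2D_+q_t-r_t .
\]
For the second inequality, the event $\{|w(0)|\ge2\}$ can be entered by a jump from $x$. It can be left only when $|w(0)|=2$, by a departure or a cancellation. Integrating shows that $p_t(x)$ is negligible.

If $|x|_1\ge2$, let $x'$ be a neighbour of $x$ that is closer to the origin. In the same way,
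\[
\frac{dp_t(x')}{dt}\ge b\big(p_t(x)-p_t(x')\big)-2D_+p_t(x')-2r_t .
\]
The claim follows by induction on $|x|_1$.

\emph{Step 3.} Let $\Lambda$ be a cube, and let $H$ be the number of its sites where $w_t\ne0$. Since $H\le1+H(H-1)$,
\[
\beta_t\le n_t+\P(w_t(0)\ne0)\le n_t+\frac1{|\Lambda|}+\frac1{|\Lambda|}\sum_{x\ne y\in\Lambda}p_t(x-y).
\]
As $\beta_t$ is nonincreasing, its limit is at most $1/|\Lambda|$. The cube is arbitrary.
\end{proof}

\subsection{Coupling from the Past}
From now on $d\ge3$. Let $U(x)$ be independent uniform variables on $[0,1]$, independent of the clocks. For $\theta\in\R$, let $\eta^\theta(x)=\lfloor\theta+U(x)\rfloor$. This field has mean $\theta$ and is nondecreasing in $\theta$.

\begin{lem}\label{lem:exist}
There is a homogeneous, square integrable stationary law $\pi_\theta$ under which the averages of the charge over large cubes tend to $\theta$ in $L^2$.
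\end{lem}
\begin{proof}
Start from $\eta^\theta$. Raising the coordinate $x$ from $\lfloor\theta\rfloor$ to $\lfloor\theta\rfloor+1$ creates one tracer. Every $K_t^{y,\eta}$ is a contraction of $\ell^2$. So the Efron--Stein inequality and homogeneity give
\[
\Var\E[\zeta_t(\psi)\mid\eta^\theta]\le\|\psi\|_2^2\le[\psi].
\]
Now integrate the formula of Lemma \ref{lem:var} over $t\in[0,T]$ and exchange the two time integrals. As $\rho$ is bounded by Proposition \ref{prop:up},
\begin{equation}\label{eq:ces}
\frac1T\int_0^T\Var\zeta_t(\psi)\,dt\le C_\theta[\psi].
\end{equation}
With $\psi=\delta_0$, this shows that the time averages of the laws of $\zeta_t$ have bounded second moments. They are translation invariant, hence tight for the norm $\|\cdot\|$. Let $\pi_\theta$ be a limit point. It has mean $\theta$.

By Lemma \ref{lem:constr}, the semigroup maps bounded local functions to bounded $\|\cdot\|$-Lipschitz functions. So $\pi_\theta$ is stationary. By Fatou's lemma, the variance of $\zeta(\psi)$ under $\pi_\theta$ is at most $C_\theta[\psi]$. For the average over a cube of side $L$, we have $[\psi]\le CL^{2-d}$.
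\end{proof}

\begin{thm}\label{thm:stat}
Let $d\ge3$, and let $\xi^{s}$ be the solution started from $\eta^\theta$ at time $s$.
\begin{enumerate}
\item The limit $\zeta^\theta_t(x)=\lim_{s\to-\infty}\xi^s_t(x)$ exists in $L^1$. It is a function of the rings before time $t$, it is covariant under space and time shifts, and it solves the dynamics. It is nondecreasing in $\theta$, and its law $\pi_\theta$ is ergodic under translations.
\item Let $\zeta_0$ be homogeneous and ergodic, with mean charge $\theta$, and independent of the clocks. Then $\E|\zeta_t(0)-\zeta^\theta_t(0)|\to0$.
\item The homogeneous stationary laws are exactly the mixtures $\int\pi_\theta\,\nu(d\theta)$ with $\int|\theta|\,\nu(d\theta)<\infty$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\beta_t$ be the density of discrepancies between the copies started from $\eta^\theta$ and from an independent sample of $\pi_\theta$. By Proposition \ref{prop:forget}, $\beta_t\to0$. For $s'<s<t$, compare $\xi^s$ and $\xi^{s'}$ with a copy started at time $s'$ from such a sample. This gives
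\[
\E|\xi_t^s(x)-\xi_t^{s'}(x)|\le\beta_{t-s}+\beta_{t-s'}.
\]
So the limit exists and has law $\pi_\theta$. The same comparison shows that the limit is unchanged when $U$ is replaced by an independent copy. It is therefore a function of the rings alone. Covariance and monotonicity pass to the limit, and so does the flow property, by Lemma \ref{lem:beta}. A covariant function of the clocks is ergodic. This proves 1.

For square integrable $\zeta_0$, claim 2 follows from Proposition \ref{prop:forget} and the mean ergodic theorem. In general, truncate $\zeta_0$ at levels $\pm M$, and let $\theta_M$ be the mean of the truncated field. By Lemma \ref{lem:beta}, the truncation changes $\zeta_t(0)$ in $L^1$ by an amount that tends to zero as $M\to\infty$, uniformly in $t$. By monotonicity, $\E|\zeta_t^{\theta_M}(0)-\zeta_t^\theta(0)|=|\theta_M-\theta|\to0$. This proves 2.

By 2 and the ergodic decomposition, the process started from any homogeneous law converges to a mixture as in 3. A stationary law equals its limit. Conversely, these mixtures are stationary, and they are homogeneous because $\E|\zeta^\theta_0(0)|\le|\theta|+\E|\zeta^0_0(0)|$.
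\end{proof}

\section{Balance Equation and Large-Scale Structure}\label{sec:bal}

In this section $d\ge3$ and $\zeta$ has law $\pi_\theta$.

\subsection{Balance Equation}
\begin{thm}\label{thm:bal}
For all $x\in\Z^d$,
\[
\Cov\big(\zeta(0),\varphi(\zeta(x))\big)=\lambda G(x)+1_{\{x=0\}}\,\E|\varphi(\zeta(0))|.
\]
\end{thm}
\begin{proof}
By Theorem \ref{thm:stat}, $\pi_\theta$ is invariant under $x\mapsto-x$. So $h(x)=\E\zeta(0)\varphi(\zeta(x))$. In the stationary regime, (\ref{eq:ode}) says that the bounded function $h-j\delta_0-\lambda G$ is harmonic. It is therefore constant. Averaging over large cubes shows that the constant is $\theta\,\E\varphi(\zeta(0))$.
\end{proof}

\begin{rem}
For $x\ne0$, the right side does not depend on $\theta$, $D_A$ or $D_B$. It is positive and not summable, whereas the stationary regime of \cite{BMN} is repulsive.
\end{rem}

\subsection{Gaussian Free Field}
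The following proposition is proved in Appendix \ref{app:hom}.

\begin{prop}\label{prop:hom}
There is a constant $\bar D=\bar D(\theta)\in[D_-,D_+]$ with the following property. For $\pi_\theta$-almost every $\eta$, every $\eta'$ that differs from $\eta$ at finitely many sites, and every $y$, the vector $Z_t^{y,\eta'}/\sqrt t$ converges in law to a centred Gaussian vector with covariance $(\bar D/d)\,\mathrm{Id}$.
\end{prop}

\begin{thm}\label{thm:gff}
Let $f:\R^d\to\R$ be continuous with compact support. As $L\to\infty$,
\[
L^{-(d+2)/2}\sum_xf(x/L)\,(\zeta(x)-\theta)
\]
converges in law to a centred Gaussian variable with variance
\[
\frac{\lambda a_d}{\bar D}\iint\frac{f(x)f(y)}{|x-y|^{d-2}}\,dx\,dy .
\]
\end{thm}
\begin{proof}
We may assume $f\not\equiv0$. Let $\psi(x)=f(x/L)$ and $F=\sum_x\psi(x)(\zeta_0^\theta(x)-\theta)$. Let $S$ be a simple random walk with rate $\bar D$, and put $\psi_t(x)=\E\psi(x+S_t)$. Let $Y$ be the compensated Poisson integral that gives weight $\pm\psi_t(x)$ to a ring of $(x,\pm)$ at time $-t<0$. Then
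\[
\Var Y=2\lambda\int_0^\infty\|\psi_t\|_2^2\,dt=\frac{\lambda}{\bar D}\sum_x\Psi(x)G(x).
\]
After division by $L^{d+2}$, this converges to the stated variance. The weights are bounded uniformly in $L$, so $L^{-(d+2)/2}Y$ has the stated Gaussian limit. It remains to show that $\Var(F-Y)=o(L^{d+2})$.

By Theorem \ref{thm:stat}, $F$ is a function of the rings before time $0$. A ring added at time $-t$ leaves the earlier states unchanged and then acts through the dynamics. So we can apply (\ref{eq:LP}) to $F-Y$ as in Lemma \ref{lem:var}. We get $\Var(F-Y)=\int_0^\infty\E\widetilde\Gamma_t(\zeta)\,dt$, where $\widetilde\Gamma_t$ is given by (\ref{eq:Gamma}) with each $K_t^{y,\eta}\psi$ replaced by $K_t^{y,\eta}\psi-\psi_t$. Put
\[
I_L(y,\eta)=L^{-d-2}\int_0^\infty\|K_t^{y,\eta}\psi-\psi_t\|_2^2\,dt .
\]
In the rest of the proof, constants may depend on $f$. By (\ref{eq:K}), $I_L\le C$. The weight $|\varphi(\zeta(0))|$ is integrable. By dominated convergence, it is enough to prove that $I_L(y,\eta)\to0$ whenever $Z^{y,\eta}$ has the Gaussian limit of Proposition \ref{prop:hom}.

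Write $t=uL^2$, and let $Z,Z',S,S'$ be independent, with primes denoting copies. Then
\[
L^{-d}\|K_t^{y,\eta}\psi-\psi_t\|_2^2=L^{-d}\,\E\big[\Psi(Z_t-Z_t')-2\Psi(Z_t-S_t)+\Psi(S_t-S_t')\big].
\]
The function $L^{-d}\Psi(x)$ is within $o(1)$, uniformly in $x$, of a fixed bounded continuous function of $x/L$. The four walks divided by $L$ have the same limit law. So the right side is bounded and tends to zero for each $u>0$. The part $u\le M$ of $I_L$ therefore tends to zero for each $M$.

For the part $u>M$, note that $(G*|\Psi|)(x)\le CL^{d+2}(1+|x|/L)^{2-d}$. By Lemma \ref{lem:green} at time $ML^2$, and the same bound for $S-S'$, the upper limit of this part is at most $C\,\E(1+\sqrt M|\mathcal N|)^{2-d}$. Here $\mathcal N$ is a nondegenerate Gaussian vector. Let $M\to\infty$.
\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{prop:hom}}\label{app:hom}

Write $\pi=\pi_\theta$. Let $\chi_t=\tau_{Z_t}\zeta_t$ be the background seen from the tracer started at the origin. This is a Markov process. We construct an invariant probability for it that is equivalent to $\pi$ and ergodic. Put $\U=\{\eta:\eta(0)\ne-1\}$.

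\emph{Step 1: $\P(\chi_t\in\U)\ge c$ for $t\ge1$ and every initial state.}
By the Markov property we may take $t=1$. Add an $A$-birth at the origin at a uniform time in $(0,1)$. Let $\tilde\zeta$ and $\tilde Z$ be the resulting background and tracer. There are at most two discrepancies between $\zeta$ and $\tilde\zeta+\delta_{\tilde Z}$. With probability at least $e^{-2D_+}$, neither moves before time $1$. On this event, monotonicity gives $Z_1=\tilde Z_1=0$ and $\tilde\zeta_1(0)=\zeta_1(0)+1$. So one of $\chi_1$ and $\tilde\chi_1$ is in $\U$.

By Mecke's formula, the modified clocks have density $H/\lambda$ with respect to the original ones, where $H$ is Poisson with mean $\lambda$. By the Cauchy--Schwarz inequality, $p=\P(\chi_1\in\U)$ satisfies $p+\sqrt{(1+1/\lambda)p}\ge e^{-2D_+}$.

\emph{Step 2: an $L^2$ bound.}
Let $\zeta_0$ have law $\pi$. We realize the tracer with extra independent randomness, as follows. At a site of charge at least $0$, it jumps to a uniform neighbour at rate $D_A$. At a site of charge $-n<0$, it follows each departing $B$-particle with probability $1/n$. This does not change the law of $(\zeta,Z)$. Indeed, in the finite systems of Lemma \ref{lem:constr} the two recipes give Markov chains with the same rates, and both converge.

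Let $Z^y$ be this tracer started at $y$, and let $M_t=\sum_y\P(Z_t^y=0\mid\zeta_0,\text{clocks})$. By translation invariance, $\E f(\chi_t)=\E[M_tf(\zeta_t)]$ for bounded $f$. So the law of $\chi_t$ has a density $m_t$ with respect to $\pi$, given by $m_t(\zeta_t)=\E[M_t\mid\zeta_t]$. Let $Z'^{\,y}$ be a second tracer in the same background, with its own extra randomness. By Jensen's inequality and translation invariance,
\begin{equation}\label{eq:m}
\int_\U m_t^2\,d\pi\le\sum_y\P\big(Z_t^0=Z_t'^{\,y},\ \zeta_t(Z_t^0)\ne-1\big).
\end{equation}

Away from $0$, the difference $W$ of the two tracers jumps to a uniform neighbour at a rate of at most $2D_+$. By a time change, it hits $0$ before time $T$ with probability no larger than that for a simple random walk of rate $2D_+$. The sum of these probabilities over $y$ is at most the mean range of that walk, hence at most $1+2D_+T$.

When $W=0$, the tracers separate at rate $2D_A$ if the charge at their site is nonnegative, and at rate $2D_B(1-1/n)$ if it is $-n$. This rate is at least $D_-$ unless the charge is $-1$. A separation lowers $G(W)$ by $1$, and $G(W)$ has no drift away from $0$. So after their first meeting, the tracers spend a mean time of at most $G(0)/D_-$ together at sites of charge other than $-1$.

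Integrate (\ref{eq:m}) over $[0,T]$, and put $\bar m_T=\frac1T\int_0^Tm_t\,dt$. With Step 1, we obtain for $T\ge2$
\begin{equation}\label{eq:mbar}
\int_\U\bar m_T^2\,d\pi\le C,\qquad\int_\U\bar m_T\,d\pi\ge c .
\end{equation}

\emph{Step 3: an invariant density.}
By Step 2, the process $\chi$ acts on densities through positive operators $R_s$ on $L^1(\pi)$ that preserve mass. We have $R_s1=m_s$ and $\|R_s\bar m_T-\bar m_T\|_1\le2s/T$. Choose a sequence of values of $T$ along which $\bar m_T\wedge k$ converges weakly in $L^2(\pi)$, say to $f_k$, for every integer $k$. Then $f_k$ increases to an integrable function $m$. By (\ref{eq:mbar}), $\int f_k\,d\pi\ge c-C/k$, so $m\ne0$.

For integers $k$ and $l$,
\[
R_s(\bar m_T\wedge k)\le(R_s\bar m_T)\wedge(km_s)\le\bar m_T\wedge l+(km_s-l)^++|R_s\bar m_T-\bar m_T|.
\]
Let $T\to\infty$ along the sequence, then $l\to\infty$, and then $k\to\infty$. This gives $R_sm\le m$. The masses are equal, so $R_sm=m$. After normalization, we have an invariant probability that is absolutely continuous with respect to $\pi$.

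\emph{Step 4: equivalence and ergodicity.}
Let $Q\ll\pi$ be any invariant probability. Start $\chi$ from $Q$, and use the original clock construction. At a uniform time $u\in(1-\epsilon,1)$, add a ring of the clock $(Z_u+x,\pm)$. By Mecke's formula, the modified state at time $1$ has a law that is absolutely continuous with respect to $Q$. With probability tending to one as $\epsilon\to0$, this state equals $\chi_1\pm\delta_x$. So the image of $Q$ under $\eta\mapsto\eta\pm\delta_x$ is absolutely continuous with respect to $Q$.

Next let $y\sim0$. On the event $\zeta_u(Z_u)\ge0$, add instead a ring of the clock $(Z_u,Z_u+y,\zeta_u(Z_u)+1)$. This moves the tracer alone. The same argument shows that the restriction of $Q$ to $\{\eta(0)\ge0\}$ has an image under $\tau_y$ that is absolutely continuous with respect to $Q$. Since
\[
\tau_y\eta=\tau_y(\eta+n\delta_0)-n\delta_{-y}\qquad\text{for every }n\ge0,
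\]
the restriction can be dropped. Thus $\{dQ/d\pi>0\}$ is translation invariant up to a $\pi$-null set. As $\pi$ is ergodic, $Q$ is equivalent to $\pi$. In particular, finite modifications preserve $\pi$-null sets.

The restriction of $Q$ to an invariant set of positive measure is again invariant, so it is also equivalent to $\pi$. Hence $Q$ is ergodic.

\emph{Step 5: conclusion.}
By the ergodic theorem, for $\pi$-almost every initial state,
\[
\frac1t\int_0^ta(\chi_s(0))\,ds\to\bar D:=\int a(\eta(0))\,Q(d\eta)\quad\text{almost surely.}
\]
By Step 4 and translation invariance, the same holds for all finite modifications of the initial state and all starting sites. The tracer is a martingale with unit jumps, and its predictable covariation is $\frac1d\int_0^ta(\chi_s(0))\,ds\cdot\mathrm{Id}$. The martingale central limit theorem completes the proof. \qed

\subsection{Table of Notation}
\begin{center}
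\begin{tabular}{|l|l|}
\hline
$\lambda$; $D_A,D_B$ & Birth rate; jump rates\\
$\zeta_t$; $\rho(t)$ & Charge; total density of particles\\
$\varphi$; $a$ & Signed departure rate; its increment\\
$w$; $\beta_t$; $r_t$ & Discrepancies; their density; their cancellation rate\\
$Z^{y,\eta}$; $K_t^{y,\eta}$ & Tracer; its averaging operator\\
$\chi_t$ & Background seen from the tracer\\
$G,G_\mu$; $\En_\mu$ & Green functions; energy\\
$\zeta^\theta$; $\pi_\theta$ & Stationary solution with mean charge $\theta$; its law\\
$\bar D$ & Effective jump rate of the tracer\\
\hline
\end{tabular}
\end{center}

\end{document}
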